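# Boyland's conjecture and Handel's realization problem for arbitrary annulus homeomorphisms

Claude

*Autonomous unpublished manuscript*

**Abstract.** Conejeros and Tal proved the strong form of Boyland's conjecture: for a homeomorphism of the closed annulus, the rotation number of a fully supported invariant measure is not an endpoint of a non-trivial rotation interval. We prove a quantitative version that holds for every homeomorphism isotopic to the identity and every invariant measure. We also extend their theorem to the open annulus and to all compact surfaces of genus zero. The same method shows that every rotation number of an orbit in the closed annulus is realized by a compact invariant set. Thus the exceptional set in Handel's 1990 theorem is empty.

## 1. Introduction

Let $\mathbb T=\mathbb R/\mathbb Z$, $\overline{\mathbb A}=\mathbb T\times[0,1]$ and $\mathbb A=\mathbb T\times\mathbb R$. Let $f$ be a homeomorphism of one of these annuli, isotopic to the identity, and let $F$ be a lift. Put
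$$D_n(z)=p_1(F^n\tilde z)-p_1(\tilde z),$$
where $\tilde z$ lifts $z$ and $p_1$ is the first coordinate. All measures are Borel probability measures.

On $\overline{\mathbb A}$, the rotation number of a point is $\operatorname{rot}(z)=\lim D_n(z)/n$ when the limit exists. That of an invariant measure is $\operatorname{rot}(\mu)=\int D_1\,d\mu$. The numbers $\operatorname{rot}(\mu)$ form a compact interval $\operatorname{Rot}(F)$. On either annulus, a number $\rho$ is **realized** if there is a non-empty compact invariant set at every point of which $D_n/n\to\rho$.

### Previous results

*Extremal measures.* Let $\alpha$ be an endpoint of $\operatorname{Rot}(F)$.

- If $\alpha$ is rational, Le Calvez and Tal [LT1, Theorem A] proved that the closure of the union of the supports of the measures with rotation number $\alpha$ carries no other rotation number.
- For arbitrary $\alpha$, Conejeros and Tal [CT, Theorem A] proved that a measure with rotation number $\alpha$ cannot have full support unless $\operatorname{Rot}(F)=\{\alpha\}$. They obtained the stronger conclusion of [LT1] in regions of instability whose boundary rotation numbers differ from $\alpha$ [CT, §6.1].

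Versions of Boyland's conjecture are also known on closed surfaces, when the rotation vectors of measures form a set with non-empty interior. See [A, LT1] for the torus and [G] for higher genus.

*Realization.* Handel [H] proved that the rotation numbers of points of $\overline{\mathbb A}$ form a closed set, and that all of them are realized except possibly for a discrete subset. Exceptions were ruled out for area-preserving diffeomorphisms by Le Calvez [L1], and for area-preserving homeomorphisms and Mather regions of instability in [CT, Theorems C and D]. For $C^{1+\varepsilon}$ Birkhoff regions of instability, Addas-Zanata and Tal [AT, Theorem 3] showed that there are at most two exceptions. The general question is stated as open in [CT].

### New results

Theorems 1 and 2 assume no conservativity, smoothness or instability.

**Theorem 1.** *Let $f$ be a homeomorphism of $\overline{\mathbb A}$ isotopic to the identity, and let $\alpha$ be an endpoint of $\operatorname{Rot}(F)$. There is a non-empty compact invariant set $Z$, all of whose points have rotation number $\alpha$, with the following property. For every compact set $K$ disjoint from $Z$ there is a constant $C_K$ such that*
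$$\mu(K)\le C_K\,|\operatorname{rot}(\mu)-\alpha|\qquad\text{for every invariant measure }\mu .$$
*In particular, $\operatorname{rot}(\mu)=\alpha$ if and only if $\operatorname{supp}\mu\subset Z$.*

Taking $\mu$ of full support gives [CT, Theorem A]. The last sentence extends [LT1, Theorem A] to irrational endpoints. To my knowledge the linear estimate is new even for rational endpoints.

**Theorem 2.** *Let $f$ be a homeomorphism of $\overline{\mathbb A}$ isotopic to the identity.*

*(a) The rotation number of any point that has one is realized. More generally, for every $z$, every limit point of $D_n(z)/n$ is realized.*

*(b) If every essential simple closed curve meets its image, then every number in $\operatorname{Rot}(F)$ is realized.*

Part (a) is optimal, since a realized number is the rotation number of a point. The hypothesis of (b) holds for non-wandering maps and for Birkhoff regions of instability. So (b) contains the realization statements of [CT], and removes both the smoothness and the two exceptions from [AT, Theorem 3].

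Now let $f$ be a homeomorphism of a compact surface $\Sigma$, with a given isotopy $I$ from the identity. The rotation vector $\operatorname{rot}(\mu)\in H_1(\Sigma,\mathbb R)$ pairs with a closed form $\omega$ as $\int\big(\int_{I(z)}\omega\big)\,d\mu(z)$. These vectors form a compact convex set $\operatorname{Rot}(f)$.

**Theorem 3.** *Let $\Sigma$ be a compact connected orientable surface of genus zero. If $f$ is isotopic to the identity and preserves a measure $\mu$ of full support, then $\operatorname{rot}(\mu)$ lies in the relative interior of $\operatorname{Rot}(f)$.*

The case of two boundary components is [CT, Theorem A]. The statement fails on the torus, by Katok's example (see [FM]). Indeed, multiply a constant irrational vector field by $\varphi=\operatorname{dist}(\cdot,0)$. The time-one map preserves the normalized measure $\varphi^{-1}\mathrm{Leb}$, whose rotation vector is an endpoint of the rotation segment.

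The annulus results follow from a dichotomy on the open annulus. Throughout, *recurrent* means both positively and negatively recurrent. A point $z$ is **regular** if it is recurrent and there is a real number $\operatorname{rot}(z)$ such that $D_{n_k}(z)/n_k\to\operatorname{rot}(z)$ whenever $n_k\to\infty$ and $f^{n_k}(z)$ stays in a compact set. An invariant measure is **regular** if almost every point is regular. This holds whenever $D_1$ is integrable.

**Theorem 4.** *Let $f$ be a homeomorphism of $\mathbb A$ isotopic to the identity, and let $\rho\in\mathbb R$. At least one of the following holds.*

*(I) Every number in a neighbourhood of $\rho$ is realized, and $f$ has a topological horseshoe in the sense of [LT2].*

*(II) There is a continuous function $\psi:\mathbb A\to[0,1]$, positive at every regular point with $\operatorname{rot}(z)\ne\rho$, such that*
$$\int\psi\,d\mu\le\int|\operatorname{rot}(z)-\rho|\,d\mu(z)\qquad\text{for every regular measure }\mu .$$

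**Corollary 5 (Boyland's conjecture on the open annulus).** *Suppose that $f:\mathbb A\to\mathbb A$ is isotopic to the identity and preserves a regular measure $\mu$ of full support, with $\operatorname{rot}\in L^1(\mu)$. Then either all regular points have the same rotation number, or there are regular points $z_\pm$ with*
$$\operatorname{rot}(z_-)<\int\operatorname{rot}\,d\mu<\operatorname{rot}(z_+).$$

The proofs use the forcing theory of [LT1, LT2]. From the proof of [CT, Theorem A] we take two ideas: cutting a positively rotating stretch out of a trajectory, and treating separately trajectories that follow a simple loop. The new step is Proposition 8, a uniform bound on deviations at returns to a neighbourhood of a recurrent point. A counting argument then replaces Atkinson's lemma and gives estimates that are uniform over all measures.

## 2. Tools from forcing theory

In Sections 2–4, $M$ is a sphere with finitely many punctures, $g$ is a homeomorphism of $M$ with an isotopy from the identity, and $\omega$ is a closed $1$-form on $M$.

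By [BCL], the isotopy is homotopic to a *maximal* isotopy $I$. Let $\operatorname{dom}(I)$ be the complement of the set of points fixed throughout $I$. By [L2], $\operatorname{dom}(I)$ carries an oriented foliation such that each path $I(z)$ is homotopic in $\operatorname{dom}(I)$, with fixed endpoints, to a *transverse* path. This means a path that locally crosses the leaves from right to left. We regard the foliation as a singular foliation of the sphere.

Put $D_n(z)=\int_{I^n(z)}\omega$, where $I^n(z)$ is the concatenation of $I(z),\dots,I(g^{n-1}z)$. Regular points, regular measures, $\operatorname{rot}$ and realized numbers are defined from $D_n$ as above.

We work in the universal cover $\pi:\tilde X\to X$ of a component $X$ of $\operatorname{dom}(I)$, with the lift $\tilde g$ given by $I$. Let $u$ be a primitive of $\pi^*\omega$. Then $D_n(z)=u(\tilde g^n\tilde z)-u(\tilde z)$. For a deck transformation $S$, define $\omega(S)$ by $u\circ S=u+\omega(S)$. This is a homomorphism.

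In the plane $\tilde X$, every leaf is a properly embedded line, and a transverse path meets it at most once. The map $\tilde g$ sends each leaf to its left side, and $\tilde g^{-1}$ sends it to its right side. Two transverse paths are *equivalent* if they meet the same leaves. We say that $\gamma$ *contains* $\sigma$ if a subpath of $\gamma$ is equivalent to $\sigma$.

The *trajectory* of $\tilde z$ is a transverse path $\gamma_{\tilde z}:\mathbb R\to\tilde X$ with $\gamma_{\tilde z}(n)=\tilde g^n\tilde z$ for $n\in\mathbb Z$. It is unique up to equivalence. A path equivalent to some $\gamma_{\tilde z}[0,r]$ is *admissible of order $r$*.

Consider three leaves $\phi,\lambda,\lambda'$, none of which separates the other two. Join $\phi$ to $\lambda$ and to $\lambda'$ by disjoint arcs that meet the three leaves only at their ends. We say that $\lambda$ is *above* $\lambda'$ relative to $\phi$ if its arc starts later along $\phi$.

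Two transverse paths through $\phi$ *intersect transversally at $\phi$*, written $\gamma\pitchfork_\phi\gamma'$, if they have subpaths through $\phi$ whose initial leaves are in one order relative to $\phi$ and whose final leaves are in the opposite order. This relation is preserved by deck transformations and by passing to paths that contain the given ones. After sliding along leaves, the two paths meet $\phi$ at the same point.

A path $\gamma$ has a **self-intersection of class $P$**, at parameters $s<t$, if $P$ is a deck transformation and $\gamma\pitchfork_\phi P\gamma$ at a leaf $\phi$ containing $\gamma(t)$ and $P\gamma(s)$.

We use the following known facts.

**(F1) Stability** [LT1, §4]. Let $i<j$ be integers. If $\tilde y$ is close enough to $\tilde z$, then $\gamma_{\tilde y}[i-1,j+1]$ contains $\gamma_{\tilde z}[i,j]$. Consequently, if $z$ is recurrent, then $\gamma_{\tilde z}$ contains deck translates of any of its compact pieces at arbitrarily late times.

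**(F2) Forcing** [LT1, Proposition 20]. Let $\gamma,\gamma'$ be admissible of orders $r,r'$, with $\gamma\pitchfork_\phi\gamma'$. The path that follows $\gamma$ up to $\phi$ and then follows $\gamma'$ is admissible of order $r+r'$.

**(F3) Realization** [LT2, Theorems M and N]. Suppose that $\gamma$ is admissible of order $r$ and has a self-intersection of class $P$ at $s<t$. Then:

1. For every $j\ge1$ there is $\tilde y$ with $\tilde g^{jr}\tilde y=P\tilde y$ whose trajectory contains $\gamma[s,t]$.
2. For every $\theta\in(0,1/r]$, the map induced by $\tilde g$ on the annulus $\tilde X/P$ has a non-empty compact invariant set whose points all have rotation number $\theta$ with respect to $P$.
3. The map $g$ has a topological horseshoe.

Let $x$ be an angular coordinate of this annulus, so that $x\circ P=x+1$. The function $u-\omega(P)x$ is $P$-invariant, hence bounded over the compact set in item 2. The projection of that set to $M$ therefore realizes $\theta\,\omega(P)$.

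**(F4) Simple trajectories** [LT1, Proposition 2]. Let $z\in\operatorname{dom}(I)$ be recurrent, and suppose that $\gamma_{\tilde z}$ intersects none of its deck translates transversally. Then $\gamma_{\tilde z}$ is equivalent to a lift $\tilde\Gamma:\mathbb R\to\tilde X$ of a simple transverse loop $\Gamma$.

**(F5) Wandering leaves** ([LT1, §3], recalled in [CT, §3.2]). On the sphere, a leaf that meets a transverse loop is wandering. That is, each of its points has a flow box that meets every leaf in at most one plaque.

## 3. The strip of a simple loop

Let $\Gamma$ be a simple transverse loop. Choose a lift $\tilde\Gamma$ and the deck transformation $T$ with $\tilde\Gamma(t+1)=T\tilde\Gamma(t)$. Let $\phi_t$ be the leaf through $\tilde\Gamma(t)$, and put
$$B=\bigcup_{t\in\mathbb R}\phi_t,\qquad U=\pi(B).$$
These sets are open, and $\partial B$ is a union of leaves. Define $h:B\to\mathbb R$ by $h=t$ on $\phi_t$. It is continuous, it increases strictly along transverse paths, and $h\circ T=h+1$.

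The loop $\Gamma$ cuts the sphere into two open discs $\Delta^-,\Delta^+$, labelled so that leaves cross from $\Delta^-$ to $\Delta^+$. A leaf therefore meets $\Gamma$ at most once. Since $\Gamma$ is simple, every deck transformation $S$ satisfies
$$SB\cap B\ne\emptyset\ \Longrightarrow\ S\in\langle T\rangle. \tag{1}$$
In particular, $\pi(\partial B)$ is disjoint from $U$.

Let $B^+$ and $B^-$ be the unions of the open positive and negative half-leaves issuing from $\tilde\Gamma$. They lie on opposite sides of the line $\tilde\Gamma$. Let $\partial^\pm$ be the part of $\partial B$ on the side of $B^\pm$. Since $\pi(B^\pm)\subset\Delta^\pm$, we have
$$\pi(\partial^\pm)\subset\Delta^\pm\setminus U. \tag{2}$$
The two sets $\Delta^\pm\setminus U$ are closed and disjoint, and their union is the complement of $U$ in the sphere.

A compact path *runs in $B$* if its interior lies in $B$.

**Lemma 6.** *If a compact piece of the trajectory of a lift of a recurrent point runs in $B$, then $h$ is bounded on its interior.*

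*Proof.* It suffices to work near an endpoint $e$ of the piece. By (F1), the projected trajectory meets the leaf of $\pi(e)$ twice. The segment between these two times is equivalent to a closed transverse path, so (F5) applies to this leaf. Hence, near $\pi(e)$, the projected piece meets each leaf at most once. As $\phi_t$ and $\phi_{t+1}$ have the same projection, $h$ varies by at most $1$ near that endpoint. ∎

**Lemma 7.** *Consider transverse paths that run in $B$ and on which $h$ is bounded.*

*(i) A path with one endpoint in $\partial^+$ and the other in $\partial^-$ intersects $\tilde\Gamma$ transversally.*

*(ii) Fix a sign $\epsilon$. Let $a$ go from a point of $B$ to $\partial^\epsilon$, with range of $h$ equal to $[a_0,a_1)$. Let $b$ go from $\partial^\epsilon$ to a point of $B$, with range $(b_0,b_1]$. If $a_0<b_0<t<a_1<b_1$, then $a\pitchfork_{\phi_t}b$.*

*Proof.* Suppose that a transverse path $c$ runs in $B$, in either direction, between $\phi_t$ and a leaf $\lambda\subset\partial^+$. Let $\phi_s$ be a leaf that $c$ does not meet and that lies on the same side of $\phi_t$ as $\lambda$. We claim that $\lambda$ is above $\phi_s$ relative to $\phi_t$.

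Near $\lambda$, the path $c$ lies in $B^+\cup\lambda$. Sliding the remaining compact part along leaves, we may assume that all of it does. Then $c$ and the segment of $\tilde\Gamma$ between $\phi_t$ and $\phi_s$ are disjoint, and they meet the three leaves only at their ends. These arcs show that neither $\lambda$ nor $\phi_s$ separates the other two leaves. The leaf $\phi_t$ does not separate them by assumption. Finally, $c$ meets $\phi_t$ later along that leaf than $\tilde\Gamma$ does. This proves the claim. In the same way, a leaf $\lambda\subset\partial^-$ is below $\phi_s$.

For (i), compare the path with a segment of $\tilde\Gamma$ that extends beyond its range of $h$ on both sides. By the claim, the path is above this segment at one end and below it at the other.

For (ii), suppose $\epsilon=+$. The initial leaf of $b$ is above the initial leaf $\phi_{a_0}$ of $a$. The final leaf of $a$ is above the final leaf $\phi_{b_1}$ of $b$. If $\epsilon=-$, both relations are reversed. ∎

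## 4. The return estimate

Call a point of $\operatorname{dom}(I)$ **crossed** if the trajectory of one of its lifts intersects transversally the trajectory of a lift of some recurrent point, possibly the point itself.

For a real number $\rho$, consider the following condition.

**(H$_\rho$)** Whenever an admissible path of order $r$ has a self-intersection of class $P$, we have $\omega(P)\ge\rho r$.

**Proposition 8.** *Assume that $\rho\le0$ and that (H$_\rho$) holds. Let $z_0\in\operatorname{dom}(I)$ be a regular point that is crossed or satisfies $\operatorname{rot}(z_0)>0$. There are a relatively compact open neighbourhood $W$ of $z_0$ and a constant $C\geq0$ such that*
$$D_n(z)-n\rho\ge-C$$
*for every recurrent point $z\in W$ and every $n\ge0$ with $g^n(z)\in W$.*

*Proof.* Fix a lift $\tilde z_0$. In each case below we choose a compact path $\xi$ contained in $\gamma_{\tilde z_0}$. By (F1), there are then an integer $r\ge1$ and a relatively compact open neighbourhood $\tilde W$ of $\tilde z_0$ such that $\gamma_{\tilde z}[-r,r]$ contains $\xi$ for all $\tilde z\in\tilde W$. We take $\tilde W$ so small that $u$ oscillates by at most $1$ on it, and we put $W=\pi(\tilde W)$.

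Given $z$ and $n$ as in the statement, choose a lift $\tilde z\in\tilde W$ and a deck transformation $S$ with $\tilde g^n\tilde z\in S\tilde W$. Then
$$|D_n(z)-\omega(S)|\le1. \tag{3}$$
The path $\eta=\gamma_{\tilde z}[-r,n+r]$ is admissible of order $n+2r$. It contains $\xi$ within the parameter interval $[-r,r]$, and $S\xi$ within $[n-r,n+r]$. By (3), it suffices to bound $\omega(S)-n\rho$ from below.

**Case 1: $z_0$ is crossed.** Choose $\xi$ and a compact piece $\sigma$ of the lifted trajectory of a recurrent point with $\xi\pitchfork_\phi\sigma$. By (F1), there is an admissible path $\tau$, of some order $L$, that contains $\sigma$ and, over a later disjoint parameter interval, a translate $R\sigma$. These data do not depend on $z$ or $n$.

For $n\le2r$ the required bound follows from relative compactness. Let $n>2r$. Since $\eta$ contains $S\xi$, we have $\eta\pitchfork_{S\phi}S\tau$. Let $\zeta$ follow $\eta$ up to $S\phi$ and then follow $S\tau$. By (F2), $\zeta$ is admissible of order $n+2r+L$.

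The path $\zeta$ contains $\xi$ and, later, $SR\sigma$. Since $SR\sigma\pitchfork_{SR\phi}SR\xi$, it has a self-intersection of class $SR$. Condition (H$_\rho$) gives
$$\omega(S)-n\rho\ge\rho(2r+L)-\omega(R).$$

**Case 2: $z_0$ is not crossed, and $\operatorname{rot}(z_0)>0$.** By (F4), $\gamma_{\tilde z_0}$ is equivalent to a lift $\tilde\Gamma$ of a simple transverse loop. Use the notation of Section 3, normalized so that $h(\tilde z_0)=0$. Take $\xi=\tilde\Gamma[-3,3]$, and require also that $\tilde W\subset B$ and $|h|<1$ on $\tilde W$.

*Suppose first that $\eta[0,n]\subset B$.* By (1), $S=T^j$ for some $j$. Since $h$ increases along $\eta[0,n]$, we have $j\ge-1$.

This applies in particular to the returns of $z_0$ itself. Along those returns $D_n(z_0)\to+\infty$, so (3) forces
$$\omega(T)>0.$$
For general $z$ in this subcase, using $\rho\le0$, we obtain $\omega(S)-n\rho\ge-\omega(T)$.

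*Suppose now that $\eta[0,n]\not\subset B$.* Let $e>0$ be the first time at which $\eta$ leaves $B$. The point $\eta(e)\in\partial B$ lies in no translate of $B$, whereas $\eta(n)\in SB$. Hence there is a last time $e'\in[e,n)$ at which $\eta$ is outside $SB$, and $S^{-1}\eta(e')\in\partial B$.

We claim that $\eta(e)$ and $S^{-1}\eta(e')$ lie in the same set $\partial^\epsilon$. Otherwise, by (2), the projection of $\eta[e,e']$ joins $\Delta^+\setminus U$ and $\Delta^-\setminus U$. Some subpath joins these sets and has its interior in $U$. A lift of that subpath runs in $B$ between $\partial^+$ and $\partial^-$. Since $z$ is recurrent, Lemmas 6 and 7(i) show that $z_0$ is crossed, a contradiction.

The point $\tilde z$ lies on a leaf met by $\xi$, and $\eta$ meets this leaf only once. So the copy of $\xi$ in $\eta$ includes the parameter $0$, and therefore ends before $e$. Likewise, the copy of $S\xi$ includes the parameter $n$ and begins after $e'$. Define two paths running in $B$:

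- $a$ is the subpath of $\eta$ from $\phi_{-3}$ to $\eta(e)$;
- $b$ is the subpath of $S^{-1}\eta$ from $S^{-1}\eta(e')$ to $\phi_3$.

By Lemma 6, their ranges of $h$ are $[-3,a_1)$ and $(b_0,3]$, where $3<a_1<\infty$ and $-\infty<b_0<-3$.

Choose the integer $k$ with $a_1-1\le b_0+k<a_1$. Then $k>0$ and
$$-3<b_0+k<a_1<3+k.$$
By Lemma 7(ii), $a$ intersects $T^kb$ transversally. Put $P=ST^{-k}$. Then $Pa$ intersects $Sb$ transversally. Since $a$ precedes $Sb$ along $\eta$, the path $\eta$ has a self-intersection of class $P$. Therefore
$$\omega(S)\ge\omega(S)-k\,\omega(T)=\omega(P)\ge\rho(n+2r).$$
This gives the required bound. ∎

**Proposition 9.** *Under the hypotheses of Proposition 8, suppose also that $\operatorname{rot}(z_0)>\rho$. There are an open neighbourhood $V$ of $z_0$ and an integer $m\ge1$ such that every regular measure $\mu$ satisfies*
$$\mu(V)\le m\int|\operatorname{rot}(z)-\rho|\,d\mu(z).$$

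*Proof.* Take $W$ and $C$ from Proposition 8. Along the returns of $z_0$ to $W$, we have $D_n(z_0)-n\rho\to+\infty$. So for some $m\geq 1$ the open set
$$V=\{z\in W:\ g^m(z)\in W,\ \ D_m(z)-m\rho>C+1\}$$
contains $z_0$.

Let $z\in V$ be regular. Put $t_0=0$, and let $t_{j+1}$ be the first time $t\ge t_j+m$ with $g^t(z)\in V$. These times exist by recurrence.

From time $t_j$ to time $t_j+m$, the quantity $D_t(z)-t\rho$ increases by more than $C+1$. From $t_j+m$ to $t_{j+1}$ it decreases by at most $C$, by Proposition 8. Hence
$$D_{t_j}(z)-t_j\rho\ge j.$$
On the other hand, the orbit visits $V$ at most $mj$ times during $[0,t_j)$. So the asymptotic frequency $\operatorname{fr}(z)$ of visits to $V$, when it exists, satisfies
$$\operatorname{fr}(z)\le m\,|\operatorname{rot}(z)-\rho|.$$

Both sides are constant along orbits, and the left side vanishes on orbits that miss $V$. The inequality therefore holds $\mu$-almost everywhere. By Birkhoff's theorem $\int\operatorname{fr}\,d\mu=\mu(V)$, and the result follows. ∎

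## 5. The annulus

### Proof of Theorem 4

Assume that (I) fails. Let $z_0$ be a regular point with $\operatorname{rot}(z_0)>\rho$. Choose integers $p$ and $q\ge1$ with $\rho<p/q<\operatorname{rot}(z_0)$.

Apply Section 2 to $M=\mathbb A$, $\omega=dx$ and $g=f^q$, with an isotopy whose lift ends at $F^q-(p,0)$. A recurrent point of $f$ is recurrent for $f^q$. Hence regular points of $f$ are regular for $g$, with $\operatorname{rot}_g=q\operatorname{rot}-p$. Put $\rho'=q\rho-p$. Then
$$\rho'<0<\operatorname{rot}_g(z_0),$$
and in particular $z_0\in\operatorname{dom}(I)$.

We check (H$_{\rho'}$). If it failed, (F3) would apply with $\omega(P)/r<\rho'$. Then $g$ would have a horseshoe and would realize every number in $[\omega(P)/r,0)$, which is a neighbourhood of $\rho'$. If a compact set $Q$ realizes $\theta$ for $g$, then $\bigcup_{0\le i<q}f^i(Q)$ realizes $(\theta+p)/q$ for $f$. So (I) would hold.

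Proposition 9 now gives an open set $V\ni z_0$ and a constant $c=mq\ge1$ such that
$$\mu(V)\le c\int|\operatorname{rot}-\rho|\,d\mu \tag{4}$$
for every regular measure $\mu$ of $f$. Conjugating by $(x,y)\mapsto(-x,y)$ gives the same conclusion when $\operatorname{rot}(z_0)<\rho$.

Countably many of these sets, $V_1,V_2,\dots$, with constants $c_1,c_2,\dots$, cover the regular points with $\operatorname{rot}\ne\rho$. Choose continuous functions $\chi_i:\mathbb A\to[0,1]$ that are positive exactly on $V_i$. By (4), the function $\psi=\sum_i2^{-i}c_i^{-1}\chi_i$ satisfies (II). ∎

### Proof of Corollary 5

Put $\rho=\int\operatorname{rot}\,d\mu$, and suppose that one of the points $z_\pm$ does not exist. Then $\operatorname{rot}=\rho$ almost everywhere. Also (I) fails, since every non-empty compact invariant set contains regular points.

By (II), $\int\psi\,d\mu=0$. As $\mu$ has full support, $\psi\equiv0$. So every regular point has rotation number $\rho$. ∎

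### Passing to compact surfaces

Let $\Sigma$ be a compact surface of genus zero with boundary, and let $(f_s)$ be an isotopy from the identity to $f$. Attach the collar $\partial\Sigma\times[0,\infty)$ and extend the isotopy by
$$f_s(x,t)=(f_s(x),(1+s)t). \tag{5}$$
This gives a homeomorphism of a punctured sphere. All its recurrent points and all its compact invariant sets lie in $\Sigma$.

For $\Sigma=\overline{\mathbb A}$, Theorem 4 yields the following.

**Proposition 10.** *Let $f$ be a homeomorphism of $\overline{\mathbb A}$ isotopic to the identity. Suppose that $\rho$ is not in the interior of the set of realized numbers. Then there is a compact invariant set $Z_\rho$, possibly empty, all of whose points have rotation number $\rho$, with the following property. For every compact set $K$ disjoint from $Z_\rho$ there is $C_K$ such that every invariant measure satisfies*
$$\mu(K)\le C_K\int|\operatorname{rot}-\rho|\,d\mu. \tag{6}$$

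*Proof.* Alternative (I) fails for the extension (5), so (II) provides a function $\psi$. Put
$$Z_\rho=\{z\in\overline{\mathbb A}:\ \psi(f^nz)=0\text{ for all }n\in\mathbb Z\}.$$
Regular points of $Z_\rho$ have rotation number $\rho$. Hence so does every invariant measure on $Z_\rho$. Taking limits of empirical measures shows that $D_n(z)/n\to\rho$ for every $z\in Z_\rho$.

By compactness of $K$, there are $N$ and $\delta>0$ with $\sum_{|n|\le N}\psi\circ f^n\ge\delta$ on $K$. Thus $\delta\mu(K)\le(2N+1)\int\psi\,d\mu$, and (II) gives (6). ∎

### Proof of Theorem 1

Realized numbers lie in $\operatorname{Rot}(F)$, so Proposition 10 applies to $\rho=\alpha$. Put $Z=Z_\alpha$. The function $\operatorname{rot}(z)-\alpha$ does not change sign, so the integral in (6) equals $|\operatorname{rot}(\mu)-\alpha|$. This is the stated estimate.

It follows that every measure with rotation number $\alpha$ is supported in $Z$. Such a measure exists, so $Z\neq\emptyset$. Conversely, every invariant measure supported in $Z$ has rotation number $\alpha$. ∎

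### Proof of Theorem 2

*The set of realized numbers is closed.* Let $\rho_k\to\rho$, where $\rho_k$ is realized by $Q_k$, and suppose that $\rho$ is not realized. Then Proposition 10 applies, and $Z_\rho$ must be empty. Apply (6) with $K=\overline{\mathbb A}$ to an invariant measure on $Q_k$. This gives $1\le C_K|\rho_k-\rho|$ for all $k$, a contradiction.

(a) We use a theorem of Franks [F, §2]: a rational number lying between the rotation numbers of two points of a compact chain transitive invariant set is the rotation number of a periodic point of $f$.

Let $\Lambda$ be the forward limit set of $z$. It is chain transitive. The rotation numbers of invariant measures on $\Lambda$ form a compact interval $J$, and $J$ contains every limit point of $D_n(z)/n$.

If $J$ is a single point, then $\Lambda$ realizes it. Otherwise, the endpoints of $J$ are attained by ergodic measures, hence by points of $\Lambda$. By Franks' theorem, every rational in the interior of $J$ is realized. By closedness, all of $J$ is realized.

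(b) If $\operatorname{Rot}(F)$ is a single point, then $\overline{\mathbb A}$ realizes it. Otherwise we use the classical Poincaré–Birkhoff theorem for homeomorphisms with the curve intersection property, as recalled in [AT, §1]. It states that every rational in the interior of $\operatorname{Rot}(F)$ is realized by a periodic orbit. Closedness again completes the proof. ∎

## 6. Surfaces of genus zero: proof of Theorem 3

With at most one boundary component there is nothing to prove. With two, the result follows from Theorem 1. So assume that $\chi(\Sigma)<0$.

By the Lefschetz–Nielsen theorem, $f$ has a fixed point whose path under the isotopy is contractible. In particular $0\in\operatorname{Rot}(f)$.

Suppose that $\operatorname{rot}(\mu)$ is not in the relative interior. Then there is a closed form $\omega$, viewed also as a linear form on homology, such that
$$\alpha:=\omega(\operatorname{rot}\mu)=\min_{\operatorname{Rot}(f)}\omega<\max_{\operatorname{Rot}(f)}\omega .$$
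Note that $\alpha\le0$. Extend $f$ by (5), extend $\omega$ to a closed form on the resulting punctured sphere, and apply Section 2 with $g=f$.

Let $E\subset\Sigma$ be the set of recurrent points $y$ that have a rotation vector $v(y)$. This means that $\frac1n\int_{I^n(y)}\omega'\to\omega'(v(y))$ for every closed form $\omega'$. The set $E$ has full measure for every invariant measure, and $v(E)\subset\operatorname{Rot}(f)$. The invariant set
$$E_0=\{y\in E:\ \omega(v(y))=\alpha\}$$
has full $\mu$-measure, so it is dense in $\Sigma$.

**Step 1: every crossed point of $E$ lies in $E_0$, and $\alpha<0$.**

Condition (H$_\alpha$) holds, because (F3) provides a periodic orbit with $\omega(v)=\omega(P)/r$, and this orbit lies in $\Sigma$.

Suppose that $y\in E\setminus E_0$ is crossed or has $\omega(v(y))>0$. Then $y\in\operatorname{dom}(I)$, and Proposition 9 gives a neighbourhood of $y$ of zero $\mu$-measure. This contradicts full support.

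So crossed points of $E$ lie in $E_0$, and $\omega\circ v\le0$ on $E$. The latter gives $\alpha<\max_{\operatorname{Rot}(f)}\omega\le0$.

**Step 2: no lifted trajectory of a recurrent point intersects one of its translates transversally.**

Otherwise, some compact piece $\sigma$ of such a trajectory intersects a translate $Q\sigma$ transversally. By (F1), there is an admissible path $\eta$, of some order $r$, that contains $\sigma$, $R_1\sigma$ and $R_2\sigma$ over successive disjoint parameter intervals, where $R_1,R_2$ are deck transformations.

Since $R_2\sigma$ intersects $R_2Q\sigma$ transversally, $\eta$ has a self-intersection of class $P=R_2Q$. Its parameters $s<t$ lie in the first and third intervals, so $\eta[s,t]$ contains $R_1\sigma$.

By (F3), for every $j\geq1$ there is a periodic point $y_j$ with $\omega(v(y_j))=\omega(P)/(jr)$ and with a lifted trajectory containing $R_1\sigma$. The path $R_1\sigma$ intersects its translate $R_1Q\sigma$ transversally, so $y_j$ is crossed. Step 1 gives $\omega(P)/(jr)=\alpha<0$ for all $j$, which is impossible.

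**Step 3: loops and speeds.**

By Step 2 and (F4), each $y\in E\cap\operatorname{dom}(I)$ determines a simple transverse loop $\Gamma_y$. A lift of $y$ determines a strip $B_y$ and a deck transformation $T_y$, as in Section 3.

*The homology class $[\Gamma_y]$ is locally constant on $E\cap\operatorname{dom}(I)$.* Indeed, take $z$ in this set close to $y$, and take nearby lifts. By (F1), the trajectory of $\tilde z$ contains $\tilde\Gamma_y[0,1]$. So it meets a leaf $\phi_0$ of $B_y$ and, later, $T_y\phi_0$. By (1), $T_y=T_z^j$ with $j\ge1$. The leaf $T_z\phi_0$ is then met by $\tilde\Gamma_y[0,1]$, so it lies in $B_y$. By (1) again, $T_z$ is a power of $T_y$. Hence $j=1$ and $[\Gamma_z]=[\Gamma_y]$.

The orbit of $\tilde y$ stays in $B_y$, and $h\to+\infty$ along it. By (1), long orbit segments that return close to $y$ therefore close up to positive powers of $\Gamma_y$. Hence
$$v(y)=s(y)[\Gamma_y]\qquad\text{for some }s(y)\ge0.$$

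Since $\alpha<0$, every $y\in E_0$ lies in $\operatorname{dom}(I)$ and satisfies $\omega([\Gamma_y])<0$. By density and local constancy, this inequality holds on all of $E\cap\operatorname{dom}(I)$. From $\omega(v(y))\ge\alpha$ we obtain
$$s(y)\le\bar s(y):=\frac{\alpha}{\omega([\Gamma_y])},\qquad\text{with equality on }E_0. \tag{7}$$

Simple loops in a finitely punctured sphere represent only finitely many homology classes. So the locally constant function $\bar s$ has a maximum $s_*>0$. By density, the maximum is attained at some $y_*\in E_0$.

**Step 4: reduction to an annulus.**

The loop $\Gamma_{y_*}$ is not homologous to zero, so it separates two punctures. Keep the two corresponding boundary components of $\Sigma$, cap all the others with discs, and extend the original isotopy radially over the caps. We obtain a homeomorphism of a closed annulus $A'\supset\Sigma$.

Let $\ell:H_1(\Sigma,\mathbb R)\to H_1(A',\mathbb R)=\mathbb R$ be induced by inclusion, with the sign chosen so that $\ell([\Gamma_{y_*}])=1$. On simple loops, $\ell$ takes only the values $0$ and $\pm1$.

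In $A'$, points of the caps have rotation number $0$. A point $y\in E$ has rotation number $\ell(v(y))$. This is $0$ if $y\notin\operatorname{dom}(I)$, and it is at most $s_*$ otherwise, by (7). It equals $s_*$ at $y_*$. Thus $s_*$ is the right endpoint of the rotation interval of $A'$.

Consider the non-empty invariant set
$$Y=\{z\in E_0:\ \ell(v(z))=s_*\}.$$
If $y\in E$ satisfies $\ell(v(y))=s_*$, then $y\in\operatorname{dom}(I)$, $\ell([\Gamma_y])=1$ and $\bar s(y)=s_*$. Local constancy and (7) then give:

$(\ast)$ *If $y\in E$ and $\ell(v(y))=s_*$, then all points of $E_0$ close enough to $y$ belong to $Y$.*

In particular, $Y$ is relatively open in $E_0$. So $\mu(Y)>0$, and the normalized restriction of $\mu$ to $Y$ has support $\overline Y$. Its rotation number in $A'$ is the endpoint $s_*$. By Theorem 1, every point of $\overline Y$ has rotation number $s_*$.

Let $x\in\overline Y$. The forward limit set of $x$ carries an invariant measure, so it contains a point $y\in E\cap\overline Y$. Then $\ell(v(y))=s_*$. By $(\ast)$ and the density of $E_0$, the point $y$ is interior to $\overline Y$ in $\Sigma$. Hence some iterate of $x$ is interior to $\overline Y$, and by invariance so is $x$.

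Thus $\overline Y$ is non-empty, open and closed, so $\overline Y=\Sigma$. But $\Sigma$ contains a fixed point with rotation vector $0$, whereas $s_*>0$. This contradiction proves Theorem 3. ∎
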